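# The Menu-Size Complexity of Near-Optimal Revenue Is Linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers $n$ items to a buyer whose item values are independent and possibly unbounded. Babaioff, Gonczarowski and Nisan [BGN17] showed that a menu of $(\log n/\varepsilon)^{O(n)}$ lotteries extracts a $1-\varepsilon$ fraction of the optimal revenue from an additive buyer. They asked whether polynomially many lotteries suffice for each fixed $\varepsilon$. We show that $n+O_\varepsilon(1)$ suffice, and that the number needed in the worst case is $(1-\varepsilon+o(1))n$. The same holds for a unit-demand buyer, for whom we also improve the quasi-polynomial-time approximation scheme of Kothari et al. [KMSSW19] to polynomial time. Our proofs use the duality framework of Cai, Devanur and Weinberg [CDW16]: we copy the optimal flow of an instance with constantly many items onto random slices of the original type space. Finally, we show that these bounds do not extend to submodular buyers. For coverage valuations over independent items, 95% of the optimal revenue can require exponentially many lotteries.

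## 1 Introduction

Two ends of the trade-off between simplicity and revenue are well understood for a single buyer with independent item values. At one end, exact optimality can require a continuum of lotteries, even for two items [DDT13]. At the other, item prices or a price on the grand bundle earn a constant fraction of the optimum, for both unit-demand buyers [CHK07, CHMS10, CMS10] and additive buyers [HN12, LY13, BILW14]. Cai, Devanur and Weinberg [CDW16] explained the latter results through a single idea. Lagrange multipliers for the incentive constraints form a flow on the type space, and every flow bounds the revenue by a virtual welfare.

This paper concerns the range in between: how complicated must a mechanism be to earn 99% of the optimum? The canonical flow of [CDW16] loses a constant factor, so it cannot answer this question. We instead take an *optimal* flow of a much smaller instance, and show that it nearly certifies the revenue of the original instance as well. We never need to know what this flow looks like.

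### 1.1 Menu Size vs. Revenue

Hart and Nisan [HN13] measure the complexity of a mechanism by its *menu size*, the number of priced lotteries that it offers. Let $C(n,\varepsilon)$ be the smallest menu size that guarantees a $1-\varepsilon$ fraction of the optimal revenue for every product distribution over $n$ items.

For an additive buyer, Babaioff, Gonczarowski and Nisan [BGN17] proved that $C(n,\varepsilon)\le(\log n/\varepsilon)^{O(n)}$. They also showed that exponential size is necessary when $\varepsilon=1/n$, and that polynomial size suffices for some constant fraction of the revenue. They left open whether $C(n,\varepsilon)$ is polynomial in $n$ for every fixed $\varepsilon$. We know of no earlier subexponential bound for small fixed $\varepsilon$.

For a unit-demand buyer, Kothari, Mohan, Schvartzman, Singla and Weinberg [KMSSW19] obtained a quasi-polynomial bound on the *symmetric* menu size, which counts lotteries only up to permutations of the items. They also gave a quasi-polynomial-time approximation scheme.

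We prove the following.

1. For additive and unit-demand buyers, $C(n,\varepsilon)\le n+O_\varepsilon(1)$, and $C(n,\varepsilon)/n\to1-\varepsilon$ as $n\to\infty$ (Theorem 12).
2. For a unit-demand buyer, a $(1-\varepsilon)$-optimal mechanism can be computed in polynomial time for each fixed $\varepsilon$. The menu size remains polynomial if lotteries may award only single items (Corollary 16).
3. For coverage valuations over independent items, 95% of the optimal revenue can require menu size $e^{n/50}$ (Theorem 17).

Our bounds determine the dependence on $n$, but not on $\varepsilon$. The additive term $O_\varepsilon(1)$ that comes out of the proof is of tower type.

### 1.2 Reducing the Number of Items

The main step is a structural result (Theorem 6). When values are bounded by a constant multiple of the optimal revenue, the seller can merge the items into constantly many bundles, and never split a bundle, at almost no loss.

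To prove this, we must bound the revenue of every mechanism for the $n$ items by the optimal revenue for the bundles. Choose one representative item from each bundle and freeze the values of all other items. The resulting slice of the type space is a copy of the bundled instance, so it carries that instance's optimal flow.

The difficulty is that the virtual value of a frozen item is its entire value. For an additive buyer, these values can add up to as much as the optimal revenue. We therefore make the representative random, choosing each item with probability proportional to its *realized* frozen value. On average over the slices, the representative's allocation then accounts for the frozen value of its whole bundle, and the excess cancels.

### 1.3 Related Work

#### 1.3.1 Duality Frameworks

From [CDW16] we use the flow form of weak and strong duality, the averaging of flows over a random parameter, and the division of types by favorite item. That framework has mostly been used for constant-factor guarantees, as in [CZ17]. Gonczarowski [Gon18] used a different duality, based on optimal transport, to prove a menu-size lower bound polynomial in $1/\varepsilon$ for two items.

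#### 1.3.2 Related Techniques

Our treatment of very large values follows earlier work. The idea of selling at most one very expensive item is from [BGN17]. The reduction to bounded distributions, which replaces each tail by a point mass, is from [KMSSW19]. We prove the version we need in Section 6.

The discounting argument of Lemma 1 is usually attributed to Nisan; see [CHK07, RW15]. Grouping items with similar distributions appears in [KMSSW19], building on [DW12]. Rubinstein [Rub16] showed that few nontrivial bundles suffice to approximate the best *partition* mechanism, whereas our benchmark is the best mechanism of any kind. Size-biasing, the coupling of rare events, and second-moment bounds for planted distributions are standard probabilistic tools.

#### 1.3.3 Approximation for a Single Buyer

The constant-factor guarantees have recently been sharpened for unit-demand buyers [JL24] and additive buyers [GH26, Hua26]. These results concern mechanism formats that can lose a constant fraction of the revenue. For a unit-demand buyer, optimal item pricing has been studied through approximation schemes [CD11], and exactly optimal lottery pricing is computationally hard [CDO+15]. Without independence, no finite menu guarantees any positive fraction of the revenue [HN13].

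**Organization.** Section 2 fixes notation, and Section 3 shows how to transplant a flow. Section 4 treats a unit-demand buyer with bounded values as a warm-up, and Section 5 treats an additive buyer. Section 6 removes the boundedness assumption. Section 7 gives the lower bound for coverage valuations.

## 2 Preliminaries

**Valuations.** A type is a vector $v\in\mathbb R_{\ge0}^n$. The buyer is *additive* if $v(S)=\sum_{j\in S}v_j$, and *unit-demand* if $v(S)=\max_{j\in S}v_j$. We write $\mathbf 1_j$ for the $j$th basis vector and $\mathbb I[\cdot]$ for an indicator.

**Menus.** An *entry* $e$ consists of a random set $X\subseteq[n]$ and a price $p\ge0$. We write $v(e)=\mathbb E[v(X)]$ and $x_j(e)=\Pr[j\in X]$. A *menu* is a closed set of entries containing the free empty entry, which is not counted in its size. The buyer selects an entry maximizing $v(e)-p$, breaking ties toward higher prices.

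Let $\mathrm{Rev}_M(D)$ be the expected payment under menu $M$ when $v\sim D$. By the taxation principle, $\mathrm{Rev}(D)=\sup_M\mathrm{Rev}_M(D)$ is the optimal revenue of any truthful (incentive compatible and individually rational) mechanism. We consider distributions for which it is finite.

**Allocation Vectors.** A menu induces a truthful mechanism $(x(\cdot),p(\cdot))$ in which type $v$ has value $v\cdot x(v')$ for reporting $v'$. For an additive buyer, $x(v)$ lies in $\mathcal X_n=[0,1]^n$. For a unit-demand buyer, we replace each awarded set by the reported favorite item in it. This preserves the value of a truthful report and does not raise the value of a false one. Then $x(v)$ lies in $\mathcal X_n=\{x\ge0:\sum_jx_j\le1\}$.

**Nearby Distributions.** Let $\|\cdot\|$ be the $\ell_1$ norm for an additive buyer and the $\ell_\infty$ norm for a unit-demand buyer. In both cases $|v(e)-v'(e)|\le\|v-v'\|$. Let $d(D,D')$ be the infimum of $\mathbb E\|v-v'\|$ over couplings of $D$ and $D'$. The next lemma does not require independence.

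**Lemma 1.** *If $d(D,D')\le\theta^2$ for some $\theta\in(0,1)$, and $\mathrm{Rev}_M(D)\le2$, then multiplying all prices in $M$ by $1-\theta$ gives a menu that earns at least $\mathrm{Rev}_M(D)-4\theta$ from $D'$.*

*Proof.* Suppose $v$ selects $e$ at price $p$, and $v'$ selects $e'$ at the discounted price $(1-\theta)p'$. Then
$$v(e)-p\ge v(e')-p',\qquad v'(e')-(1-\theta)p'\ge v'(e)-(1-\theta)p.$$
Adding these gives $p'\ge p-2\|v-v'\|/\theta$. The new revenue is therefore at least $(1-\theta)(\mathrm{Rev}_M(D)-2\theta)$. ∎

## 3 Transplanting Flows

Let $Z$ be a random type with finite support and probability mass function $f$. A *flow* assigns a number $\lambda(z,z')\ge0$ to each type $z$ and each $z'$ that is either a type or the sink $\varnothing$, subject to
$$f(z)+\sum_{z'}\lambda(z',z)=\sum_{z'}\lambda(z,z')\quad\text{for every type }z.$$
Its *virtual value function* is
$$\Phi(z)=z-\frac1{f(z)}\sum_{z'}\lambda(z',z)(z'-z).$$

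**Theorem 2** ([CDW16], for one buyer). *For every flow, the expected revenue of a truthful mechanism is at most the expected virtual value of its allocation. This holds for arbitrary valuation functions. For an additive or unit-demand buyer with $K$ items, some flow satisfies*
$$\mathbb E\Big[\max_{x\in\mathcal X_K}\Phi(Z)\cdot x\Big]=\mathrm{Rev}(Z).$$

We call such a flow *optimal*. It also gives a bound for instances with more items.

**Lemma 3 (Transplanted Flow).** *Let $Z$ be a finitely supported type for $K$ items, and let $\Phi$ come from an optimal flow for $Z$. Let $(c,J)$ be random and independent of $Z$, where $c\in\mathbb R^n$ is bounded and $J_1,\dots,J_K\in[n]$ are distinct. Suppose that*
$$v=c+\sum_kZ_k\mathbf 1_{J_k}$$
*is always nonnegative. Then every truthful mechanism $(x,p)$ for $n$ items satisfies*
$$\mathbb E[p(v)]\le\underbrace{\mathbb E\Big[\sum_k\Phi_k(Z)\,x_{J_k}(v)\Big]}_{\mathrm{Model}}+\underbrace{\mathbb E[c\cdot x(v)]}_{\mathrm{Frozen}}.$$

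*Proof.* Fix $(c,J)$. The map $z\mapsto c+\sum_kz_k\mathbf 1_{J_k}$ is injective, so it carries the optimal flow to a flow on its image. Differences of types do not involve $c$. Hence the image of $z$ has virtual value $c+\sum_k\Phi_k(z)\mathbf 1_{J_k}$. Apply Theorem 2, and average over $(c,J)$. ∎

Call $D$ *bounded* if it is a product distribution on $[0,1]^n$ with $\mathbb E[v([n])]\le1$. From here through Section 5, $D$ is bounded and $\alpha\le1/20$ is the reciprocal of an integer.

**Definition 4 (Model).** An *$\alpha$-model* of $D$ consists of a partition $B_1,\dots,B_K$ of the items, a finitely supported type $Z$ for $K$ items, and a distribution $D'$ on $\mathbb R^n_{\ge0}$, such that:

1. $d(D,D')\le12\alpha$;
2. $\mathrm{Rev}(D')\le\mathrm{Rev}(Z)+3\alpha$;
3. for $v\sim D'$, the law of $(v(B_1),\dots,v(B_K))$ is within distance $2\alpha$ of the law of $Z$.

**Lemma 5.** *Given an $\alpha$-model, some menu of size at most $|\mathrm{supp}(Z)|$ earns at least $\mathrm{Rev}(D)-32\sqrt\alpha$ from $D$.*

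*Proof.* By Lemma 1 and the first two properties, $\mathrm{Rev}(Z)\ge\mathrm{Rev}(D)-4\sqrt{12\alpha}-3\alpha$.

Passing from item values to bundle values does not increase distances. So the bundle values under $D$ are within distance $14\alpha$ of $Z$, and in particular $\mathrm{Rev}(Z)\le1+14\alpha\le2$.

Take an optimal menu for $Z$ with one entry per type and allocations in $\mathcal X_K$. Let its $k$th item stand for $B_k$, and discount it as in Lemma 1. This loses at most another $4\sqrt{14\alpha}$. ∎

The next two sections construct $\alpha$-models in which $K$ and $|\mathrm{supp}(Z)|$ are bounded in terms of $\alpha$ alone. Together with Lemma 5, they prove our structural result.

**Theorem 6.** *For every $\tau>0$ there are $K_0(\tau)$ and $N_0(\tau)$ with the following property. For every $n$ and every bounded $D$, additive or unit-demand, there are a partition of the items into at most $K_0(\tau)$ bundles and a menu of size at most $N_0(\tau)$ that earns at least $\mathrm{Rev}(D)-\tau$. The menu awards only unions of bundles, and for a unit-demand buyer it awards at most one bundle.*

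## 4 Warm Up: A Unit-Demand Buyer

**Proposition 7.** *For a unit-demand buyer, $D$ has an $\alpha$-model with $K$ and $|\mathrm{supp}(Z)|$ bounded in terms of $\alpha$.*

Round all values down to multiples of $\alpha$, which we call *levels*. This moves $D$ by at most $\alpha$, and we work with the rounded values below. We aim for bundles whose value almost always equals a fixed *floor*. Many items of the bundle will attain the floor, so that a representative can hide among them.

**Forming the Bundles.** Visit the levels $\ell=1,1-\alpha,\dots,0$ in order. On arriving at level $\ell$, let $U$ be the set of items not yet in a bundle, and let $a_j=\Pr[v_j>\ell]$. We maintain the invariant $\sum_{j\in U}a_j\le A$, where $A\ge1$ depends only on $\alpha$ and $\ell$. Initially $A=1$.

Set $\eta=\alpha^2/A$. Divide the distributions on the levels above $\ell$ into $G$ cells of total variation diameter at most $\eta$, by rounding each probability down to a multiple of $\alpha\eta$. (For $\ell=1$, use a single cell.) Assign item $j$ to the cell of $\nu_j$, the law of $v_j$ given $v_j>\ell$. Items with $a_j=0$ go to any cell. Put $H=G+A/\eta$ and $R=(H/\alpha^2)^4$, and proceed as follows.

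1. Call $j\in U$ a *candidate* if $a_j\le\eta$ and $\Pr[v_j=\ell]\ge Ra_j$.
2. Pack the candidates of each cell greedily into sets with $\sum_ja_j\le2\eta$, so that all but one set per cell have $\sum_ja_j\ge\eta$. This creates at most $H$ sets.
3. Each set with $\sum_j\Pr[v_j=\ell]\ge R$ becomes a bundle with floor $\ell$.

An item that remains in $U$ has $a_j>\eta$, or has $\Pr[v_j=\ell]<Ra_j$, or lies in a set rejected in Step 3. The remaining items therefore satisfy
$$\sum_j\Pr[v_j\ge\ell]\le A+A/\eta+RA+HR.$$
We take the right side as the next value of $A$. After level $0$, the left side counts the remaining items, and we make each of them a singleton bundle without a floor. The total number of bundles is thus bounded in terms of $\alpha$.

**Choosing the Slices.** We treat the bundles independently. For a singleton $B_k=\{j\}$ without a floor, let $Z_k$ have the law of $v_j$, and put $J_k=j$ and $c_j=0$.

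Now let $B_k$ have floor $\ell$, and use the parameters of that level. Let $a=\sum_{j\in B_k}a_j$. Let $Q$ be the product law of $(v_j)_{j\in B_k}$ conditioned on all these values being at most $\ell$, and let $s_j=Q(v_j=\ell)$. Then $s_j\ge Ra_j$ and $\sum_js_j\ge R$. Define a probability vector on $B_k$ by
$$w_j=\begin{cases}a_j/a&\text{if }a\ge R^{-1/2},\\ s_j/\sum_is_i&\text{otherwise.}\end{cases}$$
In both cases $w_j\le s_j/\sqrt R$.

Draw $J_k$ from $w$, set $c_{J_k}=0$, and draw the other coordinates of $c$ in $B_k$ from $Q$. Independently, let $Z_k=\ell$ with probability $1-a$. Otherwise draw $Z_k$ from $\nu_i$, for one fixed $i\in B_k$ with $a_i>0$.

**Lemma 8.** *On the coordinates in $B_k$, the laws of $v$ and of $c+Z_k\mathbf 1_{J_k}$ are within total variation distance $3\eta a+2R^{-1/4}$.*

*Proof.* Let $Q_j$ be $Q$ with the $j$th marginal replaced by $\nu_j$, and consider the mixture
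$$(1-a)Q+\sum_ja_jQ_j.$$
Under the true law, no value exceeds $\ell$ with probability at least $1-a$, and only $v_j$ does with probability at least $a_j(1-a)$. So the true law is within $a^2\le2\eta a$ of the mixture.

Given $Z_k=\ell$, the vector $c+\ell\mathbf 1_{J_k}$ has density $\sum_{j:w_j>0}(w_j/s_j)\mathbb I[v_j=\ell]$ with respect to $Q$. This density has mean $1$ and variance at most $\sum_{j:w_j>0}w_j^2/s_j\le R^{-1/2}$. Hence this conditional law is within $R^{-1/4}$ of $Q$.

It remains to compare the parts of mass $a$. If $a\ge R^{-1/2}$, then $aw_j=a_j$, and these parts differ only in the use of $\nu_i$ for $\nu_j$. This contributes at most $a\eta$. Otherwise they contribute at most $a<R^{-1/2}$. ∎

*Proof of Proposition 7.* If there is a bundle with a floor, choose one, $B_{k^*}$, whose floor $\ell^*$ is highest. Redefine $Z_{k^*}$ to be the constant $\ell^*$, which changes it with probability at most $2\alpha^2\le\alpha$. Let $D'$ be the law of $c+\sum_kZ_k\mathbf 1_{J_k}$.

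The errors in Lemma 8 sum to at most $3\eta A+2HR^{-1/4}=5\alpha^2$ per level, and there are at most $2/\alpha$ levels. Values lie in $[0,1]$, so total variation distance bounds $d$. Including the rounding and the change to $Z_{k^*}$, we get $d(D,D')\le12\alpha$. Under $D'$ we have $v(B_k)=Z_k$ exactly, which gives the third property.

For the second property, a constant coordinate has virtual value equal to its value, so $\Phi_{k^*}\equiv\ell^*$. Every $c_j$ is at most $\ell^*$, and $c$ vanishes on the representatives. (If no bundle has a floor, then $c=0$.) Since $\sum_jx_j\le1$, Lemma 3 gives
$$\mathrm{Rev}(D')\le\mathbb E\big[\max\{0,\Phi_1(Z),\dots,\Phi_K(Z)\}\big]=\mathrm{Rev}(Z).$$
Finally, $|\mathrm{supp}(Z)|\le(1+1/\alpha)^K$. ∎

## 5 An Additive Buyer

**Proposition 9.** *For an additive buyer, $D$ has an $\alpha$-model with $K$ and $|\mathrm{supp}(Z)|$ bounded in terms of $\alpha$.*

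An additive buyer can enjoy all frozen items at once, so one bundle of constant value no longer covers the term Frozen. We will make this term cancel instead.

**Separating Large and Small Values.** For $\delta\in(0,1]$, define
$$\gamma=\alpha\delta,\qquad\eta=\alpha^2\delta^2,\qquad K(\delta)=\Big(1+\frac1{\alpha\gamma^2}\Big)^{1/\gamma}+\frac2\eta.$$
Let $\delta_0=1$ and $\delta_{i+1}=\alpha^2\delta_i/K(\delta_i)$. The intervals $(\delta_{i+1},\delta_i]$ are disjoint and $\sum_j\mathbb E[v_j]\le1$. So for some $i<1/\alpha$, the values in $(\delta_{i+1},\delta_i]$ contribute at most $\alpha$ to this sum. Fix $\delta=\delta_i$ and $\delta'=\delta_{i+1}$, with the corresponding $\gamma$ and $\eta$.

Let $\pi_j=\Pr[v_j>\delta]$, so that $\sum_j\pi_j\le1/\delta$. We replace $v_j$ by a sum $y_j+b_j$ of independent large and small parts. The cost of each step is its total expected $\ell_1$ change.

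1. Set values in $(\delta',\delta]$ to zero. This costs at most $\alpha$.
2. Let $y_j=v_j\mathbb I[v_j>\delta]$. If $v_j\le\delta$, let $b_j=v_j$. Otherwise draw $b_j$ afresh from the law of $v_j$ given $v_j\le\delta$, taking $b_j=0$ if $\pi_j=1$. Now $b_j\in[0,\delta']$ is independent of $y_j$. This costs at most $\delta'/\delta\le\alpha$.
3. Add the constant $\gamma\pi_j+\alpha/n$ to $b_j$, and let $\mu_j=\mathbb E[b_j]$. This costs at most $2\alpha$. Now $\mu_j>\gamma\pi_j$ and $\sum_j\mu_j\le2$.
4. Round $y_j$ down to a multiple of $\gamma$. This costs at most $\alpha$, and leaves at most $1/\gamma$ positive levels.
5. For each positive level $\ell$, round $\Pr[y_j=\ell]/\mu_j$ down to a multiple of $\alpha\gamma$, moving the spare probability to $y_j=0$. This costs at most $\alpha\sum_j\mu_j\le2\alpha$.

Let $D_1$ be the law of $y+b$. Then $d(D,D_1)\le7\alpha$. Each $b_j$ is positive, lies in an interval of length $\delta'$, and has variance at most $\delta'\mu_j$.

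**Forming the Bundles.** The *profile* of item $j$ is the vector $(\Pr[y_j=\ell]/\mu_j)_{\ell>0}$. Its entries are multiples of $\alpha\gamma$ in $[0,1/\gamma]$.

Each item with $\mu_j>\eta$ forms a *heavy* bundle by itself. Pack the other items of each profile greedily into *light* bundles with $\sum_j\mu_j\le2\eta$, so that all but one bundle per profile have $\sum_j\mu_j\ge\eta$. The number of bundles is $K\le K(\delta)$, and so $K\delta'\le\alpha^2$.

Write $m_k=\sum_{j\in B_k}\mu_j$ and $a_k=\sum_{j\in B_k}\Pr[y_j>0]$. Then
$$\sum_ka_k\le1/\delta,\qquad\text{and}\qquad a_k\le m_k/\gamma\le2\alpha\delta\ \text{ for light }B_k.\tag{1}$$
Let $Y_1,\dots,Y_K$ be independent, where $Y_k$ equals $\ell>0$ with probability $\sum_{j\in B_k}\Pr[y_j=\ell]$ and equals $0$ otherwise. Put $Z_k=Y_k+m_k$. Then $|\mathrm{supp}(Z)|\le(1+1/\gamma)^K$.

**Choosing the Slices.** Independently for each bundle, and independently of $Y$ and $b$, choose $J_k=j\in B_k$ with probability $\mu_j/m_k$. Obtain $\hat b$ from $b$ by redrawing each representative's coordinate from its *size-biased* law. For item $j$, this law has density $b_j/\mu_j$ with respect to the law of $b_j$.

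The choice has two useful consequences. First, if $P$ is the law of $b$ on $B_k$, then the joint law of $J_k$ and $\hat b$ on $B_k$ is
$$\frac{\mu_j}{m_k}\cdot\frac{\hat b_j}{\mu_j}\,P(d\hat b)=\frac{\hat b_j}{m_k}\,P(d\hat b).$$
So, given $\hat b$, the representatives are independent and
$$\Pr[J_k=j\mid\hat b]=\hat b_j/\hat b(B_k).\tag{2}$$
Second, size-biasing stays within the support, so $\|\hat b-b\|\le K\delta'$. By the variance bound and Cauchy–Schwarz,
$$\sum_k\mathbb E\big|\hat b(B_k)-m_k\big|\le K\delta'+\sum_k\sqrt{\delta'm_k}\le K\delta'+\sqrt{2K\delta'}\le2\alpha.\tag{3}$$

Set $c=\hat b-\sum_km_k\mathbf 1_{J_k}$, and let $D'$ be the law of
$$v=c+\sum_kZ_k\mathbf 1_{J_k}=\hat b+\sum_kY_k\mathbf 1_{J_k}.$$

**Lemma 10.** $d(D_1,D')\le5\alpha$.

*Proof.* Items in a bundle share a profile. So for $j\in B_k$ and $\ell>0$,
$$\Pr[J_k=j,\ Y_k=\ell]=\Pr[y_j=\ell].$$
For a heavy bundle, $Y_k\mathbf 1_{J_k}$ therefore has exactly the law of $y$ on $B_k$.

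For a light bundle, $y$ restricted to $B_k$ equals $\ell\mathbf 1_j$ with probability between $(1-a_k)\Pr[y_j=\ell]$ and $\Pr[y_j=\ell]$. We can thus couple the two vectors to agree whenever $y$ has exactly one nonzero coordinate in $B_k$. Off this event, each vector contributes at most $a_k^2$ to the expected $\ell_1$ distance. By (1), the total over light bundles is at most $2\sum_{\text{light}}a_k^2\le4\alpha$.

These couplings can be taken independent of one another and of $b$. Adding $\|\hat b-b\|\le\alpha$ finishes the proof. ∎

**Lemma 11.** *For every truthful mechanism, $\mathrm{Frozen}\le3\alpha$.*

*Proof.* Write $x=x(v)$. Then $c\cdot x=\sum_kF_k$, where
$$F_k=\sum_{j\in B_k}\hat b_jx_j-m_kx_{J_k}.$$
For a heavy bundle, $F_k=(\hat b(B_k)-m_k)x_{J_k}\le|\hat b(B_k)-m_k|$.

For a light bundle, condition on $\hat b$, on $Y$, and on all representatives other than $J_k$. If $Y_k=0$, then $v$, and hence $x$, does not depend on $J_k$. By (2), the conditional expectation of $F_k$ is then
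$$\big(\hat b(B_k)-m_k\big)\sum_{j\in B_k}\frac{\hat b_j}{\hat b(B_k)}\,x_j\le\big|\hat b(B_k)-m_k\big|.$$
If $Y_k>0$, which has probability $a_k$, we use $F_k\le\hat b(B_k)\le|\hat b(B_k)-m_k|+2\eta$.

Summing over the bundles and using (1) and (3) gives $\mathrm{Frozen}\le2\alpha+2\eta/\delta\le3\alpha$. ∎

*Proof of Proposition 9.* Lemma 10 gives $d(D,D')\le12\alpha$. Since $(x_{J_k})_k\in[0,1]^K$, Theorem 2 gives $\mathrm{Model}\le\mathrm{Rev}(Z)$. The second property then follows from Lemmas 3 and 11. The third is (3). Finally, $\delta$ is one of $1/\alpha$ numbers determined by $\alpha$, so $K$ and $|\mathrm{supp}(Z)|$ are bounded in terms of $\alpha$. ∎

## 6 Unbounded Values

We now prove the main theorem, treating both kinds of buyer together.

**Theorem 12.** *For every $\tau>0$ there is $N(\tau)$ with the following property. For an additive or unit-demand buyer, every product distribution $D$ over $n$ items, and every integer $0\le t\le n$, some menu of size at most $t+N(\tau)$ earns at least $(t/n-\tau)\mathrm{Rev}(D)$. Moreover, for every $\varepsilon\in(0,1)$,*
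$$(1-\varepsilon)n\le C(n,\varepsilon)\le n+N(\varepsilon)\qquad\text{and}\qquad\lim_{n\to\infty}\frac{C(n,\varepsilon)}n=1-\varepsilon.$$

Call a product distribution *tame* if $z\Pr[v([n])\ge z]\le6$ for all $z>0$. Let $V_z$ be the value of the grand bundle after each item value is capped at $z$. All constants hidden by $O(\cdot)$ in this section are absolute.

**Lemma 13.** *For a tame distribution and $z\ge12$,*
$$\sum_j\Pr[v_j\ge z]\le12/z,\qquad\mathbb E[V_z]=O(\log z),\qquad\mathbb E[V_z^2]=O(z\log z).$$

*Proof.* We have $\prod_j(1-\Pr[v_j\ge z])\ge1-6/z$. So the sum is at most $-\ln(1-6/z)\le12/z$.

For a unit-demand buyer, $V_{12}\le12$. For an additive buyer, let $\mu=\mathbb E[V_{12}]$, so that the variance of $V_{12}$ is at most $12\mu$. If $\mu\ge96$, Chebyshev's inequality gives $\Pr[V_{12}\ge\mu/2]\ge1/2$, contradicting tameness. In both cases, integrating the first bound gives $\mathbb E[V_z]\le96+12\ln z$.

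The last bound follows from $\mathbb E[V_z^2]\le\mathbb E[V_z]^2+z\,\mathbb E[V_z]$. ∎

Fix $h\ge12$ and put $W=h^4$. Let $D^c$ be $D$ conditioned on all values being at most $h$, and let $r_j=\sup_{z\ge W}z\Pr[v_j\ge z]$. For a menu $M$, let $q_j(M)=\sup_{e\in M}x_j(e)$, and define
$$\mathrm{Val}(M)=\underbrace{\mathrm{Rev}_M(D^c)}_{\mathrm{Core}}+\underbrace{\sum_j(1-q_j(M))\,r_j}_{\mathrm{Tail}}.$$
To interpret Tail, note that a buyer with a huge value for item $j$ can get it from $M$ with probability $q_j(M)$. Only the remaining probability can be sold to her at a high price. The next two lemmas show that Val describes the revenue almost exactly.

**Lemma 14.** *Let $D$ be tame, let $M$ be a menu, and let $M_0$ consist of its entries with price at most $h^2$. The revenue that $M$ earns from types with $\max_jv_j\notin(h,W)$ is at most $\mathrm{Val}(M_0)+O(h^{-1}\log h)$.*

*Proof.* First consider types with $\max_jv_j\le h$. Those paying at most $h^2$ would pay the same in $M_0$, so they contribute at most $\mathrm{Rev}_{M_0}(D^c)$. The others contribute at most
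$$\mathbb E\big[V_h\,\mathbb I[V_h>h^2]\big]\le\mathbb E[V_h^2]/h^2=O(h^{-1}\log h).$$

Divide the types with $\max_jv_j\ge W$ into regions $R_j$ by favorite item, breaking ties by index. Fix $j$ and $v_{-j}$, and write $q_j=q_j(M_0)$. On this slice of $R_j$, every entry has value $v(e)=x_j(e)v_j+g(e)$, where $g(e)\in[0,v([n]\setminus j)]$ does not depend on $v_j$. For the entry $e$ that $v$ selects, at price $p$, put
$$\tilde x=x_j(e)-q_j,\qquad\tilde p=p-g(e)-h^2.$$

The rule $(\tilde x,\tilde p)$ is incentive compatible in $v_j$ on the slice. The entries of $M_0$ guarantee the buyer utility at least $q_jv_j-h^2$, so also $\tilde xv_j-\tilde p\ge0$. In particular, $\tilde p>0$ implies $0<\tilde x\le1-q_j$.

The pairs with $\tilde p>0$ thus form a single-item menu that allocates with probability at most $1-q_j$. Each type with $\tilde p>0$ finds its own pair optimal in this menu, and all these types have $v_j\ge W$. Posted prices are optimal for one item [Mye81], so
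$$\mathbb E\big[\tilde p\,\mathbb I[v\in R_j]\mid v_{-j}\big]\le(1-q_j)r_j.$$

It remains to bound $p-\tilde p\le h^2+v([n]\setminus j)$. On $R_j$, all other values are at most $v_j$. By independence and Lemma 13, the total contribution is at most
$$\sum_j\mathbb E\big[(h^2+O(\log v_j))\,\mathbb I[v_j\ge W]\big]=O\Big(\frac{h^2+\log W}W\Big).\qquad∎$$

**Lemma 15.** *Let $D$ be tame, let $M$ be a menu, and let $T\subseteq[n]$. One can add at most $|T|$ entries to $M$, each offering a single item, so that the revenue from $D$ is at least*
$$\Big(1-\frac7h\Big)\Big(\mathrm{Rev}_M(D^c)+\sum_{j\in T}(1-q_j(M))r_j\Big)-\frac{24}{h^3}.$$

*Proof.* Write $q_j=q_j(M)$. For $j\in T$, choose $z_j\ge W$ with $z_j\Pr[v_j\ge z_j]\ge(1-1/h)r_j$. Offer item $j$ at price $(1-q_j)z_j-h$, provided this price exceeds $h$.

With probability at least $1-6/h$, all values are at most $h$. The buyer then ignores the new entries, and pays $\mathrm{Rev}_M(D^c)$ in conditional expectation.

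Let $E_j$ be the event that $v_j\ge z_j$ and $v([n]\setminus j)<h$. These events are disjoint from one another and from the previous event, and $\Pr[E_j]\ge(1-6/h)\Pr[v_j\ge z_j]$. On $E_j$, the new entry for $j$, if present, gives utility at least $q_jv_j+h$, and every other entry gives strictly less. Whether or not it is present, the buyer therefore pays at least $(1-q_j)z_j-2h$. Sum over $j$, using $2h\sum_j\Pr[v_j\ge W]\le24/h^3$. ∎

*Proof of Theorem 12.* Assume $\tau\le1/10$, and scale so that $\mathrm{Rev}(D)\le1$. We will obtain revenue $(t/n)\mathrm{Rev}(D)-O(\tau)$. Taking $\mathrm{Rev}(D)=1$ and rescaling $\tau$ then gives the first claim. Note that $z\Pr[v([n])\ge z]\le1$ for all $z$, so $D$ is tame.

Let $h_0$ be sufficiently large in terms of $\tau$, and let $h_{i+1}=h_i^4$. Fix a menu $M^*$ earning at least $\mathrm{Rev}(D)-\tau$. For some $i<\lceil1/\tau\rceil$, types with $\max_jv_j\in(h_i,h_{i+1})$ contribute at most $\tau$ to its revenue. Take $h=h_i$. Lemma 14 gives
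$$\mathrm{Val}(M^*_0)\ge\mathrm{Rev}(D)-3\tau.$$
Lemma 15, applied to the empty menu with $T=[n]$, gives $\sum_jr_j\le2$.

Define a product distribution $\bar D$ in which item $j$ has value $W$ with probability $r_j/W$, and is otherwise drawn from its marginal in $D^c$. Then $\bar D$ has no values in $(h,W)$. It has the same $D^c$ and the same $r_j$ as $D$, and hence the same function Val.

The distribution $D^c$ is stochastically dominated by $D$ capped at $h$, and the values equal to $W$ have total expectation at most $2$. So under $\bar D$,
$$\Pr[v([n])\ge z]\le\frac2z+\frac4z,\qquad\mathbb E[v([n])]\le O(\log h)+2\le W.$$
Thus $\bar D$ is tame, and it becomes bounded when values are divided by $W$. We now pass from $D$ to $\bar D$ and back.

1. By Lemma 15 applied to $\bar D$ and $M_0^*$, we have $\mathrm{Rev}(\bar D)\ge\mathrm{Rev}(D)-O(\tau)$.
2. By Theorem 6, some menu $M'$ of size at most $N_0(\tau/W)$ earns at least $\mathrm{Rev}(\bar D)-\tau$ from $\bar D$.
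3. By Lemma 14 applied to $\bar D$ and $M'$, we have $\mathrm{Val}(M'_0)\ge\mathrm{Rev}(D)-O(\tau)$.
4. Let $T$ contain the $t$ items with the largest $(1-q_j(M'_0))r_j$. By Lemma 15 applied to $D$, adding at most $t$ entries to $M'_0$ gives revenue at least $(t/n)\mathrm{Rev}(D)-O(\tau)$.

Since $W$ is one of finitely many numbers determined by $\tau$, the first claim follows. It implies that
$$C(n,\varepsilon)\le\lceil(1-\varepsilon+\tau)n\rceil+N(\tau)\qquad\text{for all }0<\tau\le\varepsilon.$$

It remains to show $C(n,\varepsilon)\ge(1-\varepsilon)n$, for which we use an argument of [HN13]. Let $v_j=G^j$ with probability $G^{-j}$, and $v_j=0$ otherwise. If each item $j$ is offered alone at price $(1-1/G)G^j$, the buyer takes her most valuable item. So the revenue tends to $n$ as $G\to\infty$.

On the other hand, an entry with price $z>0$ earns at most $z\Pr[v([n])\ge z]$. If it ever sells, let $j$ be the least index with $G+\dots+G^j\ge z$. A sale requires a nonzero value for some item $i\ge j$, so the entry earns at most $(1-1/G)^{-2}$. Letting $G\to\infty$ completes the proof. ∎

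**Corollary 16.** *Fix $\varepsilon>0$. For a unit-demand buyer with independent values, a menu of polynomially many lotteries over single items earns at least $(1-\varepsilon)\mathrm{Rev}(D)$. If the marginals have finite support and are listed explicitly with rational entries, such a menu can be computed in polynomial time.*

*Proof.* Use the construction above with $t=n$. Each entry of $M'_0$ is a lottery over at most $K$ disjoint bundles, where $K$ is bounded in terms of $\varepsilon$. Replace it by the at most $n^K$ entries obtained by choosing one item from each bundle, all at the same price. The buyer can choose her favorite item in each bundle, so her utility and payment are unchanged.

For the algorithm, compute the optimal revenue $\rho$ of a single-item auction among $n$ bidders with values $v_1,\dots,v_n$. It satisfies $\rho/2\le\mathrm{Rev}(D)\le2\rho$ [CHMS10, CMS10], so dividing values by $2\rho$ gives $1/4\le\mathrm{Rev}(D)\le1$.

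For each of the constantly many choices of $h$, build $\bar D$ and the model of Section 4. Solve the revenue linear program for $Z$, which has constantly many variables, to obtain $M'_0$. Evaluate $\mathrm{Val}(M'_0)$ by enumerating the polynomially many vectors of bundle values. Finally, apply Lemma 15 to the choice of $h$ for which Val is largest. ∎

## 7 Beyond Additive and Unit-Demand Buyers

Constant-factor guarantees for simple mechanisms extend to valuations that are *subadditive over independent items* [RW15]. In this class each item has an independent private attribute, and $v(S)$ is a monotone subadditive function that depends only on the attributes of the items in $S$.

Theorem 12 does not extend this far. It fails already for *coverage* valuations, where an item's attribute is a subset of a weighted universe and $v(S)$ is the weight of the union. These valuations are submodular.

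**Theorem 17.** *For all sufficiently large $n$, there is a coverage buyer over $n$ independent items such that every menu earning 95% of the optimal revenue has size at least $e^{n/50}$.*

*Proof.* Let the items be $0,1,\dots,m$, where $m=n-1$. The universe has elements $a_1,\dots,a_m,b_1,\dots,b_m$ of weight $1/m$ each, and an element $*$ of weight $1$. Each item has its own fair coin.

- Item $j\ge1$ covers $a_j$, and covers $b_j$ as well if its coin is heads. Let $A$ be the set of items $j\ge1$ with heads.
- Item $0$ covers $*$, together with either all the $a_j$ (state $L$) or all the $b_j$ (state $H$).

For $S\subseteq[m]$, the value $v(S)\le2$ does not depend on the state, while
$$v_L(S\cup\{0\})=2+\frac{|S\cap A|}m,\qquad v_H(S\cup\{0\})=2+\frac{|S|}m.$$

*A large menu.* Fix a small $\tau>0$. Offer every set $S\cup\{0\}$ with $|S|=\lfloor m/2\rfloor$ at price $5/2-\tau$, and offer all items at price $3-2\tau$. In state $H$ the buyer takes all items. In state $L$ she pays at least $5/2-\tau$ with probability tending to $1$. So the optimal revenue is at least $11/4-o(1)$.

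*A flow for small menus.* For each $A$, send all the mass of type $(H,A)$ to type $(L,A)$, and send the mass of both from there to the sink. The virtual valuation in state $H$ is $v_H\le3$. In state $L$ it is $2v_L-v_H$. This is at most $2$ on sets without item $0$, and on $S\cup\{0\}$ it equals
$$2+\frac1m\sum_{j\in S}\sigma_j,\qquad\text{where }\sigma_j=2\,\mathbb I[j\in A]-1.$$

In state $L$, an entry with lottery $X$ therefore has virtual value at most
$$2+\frac1m\sum_j\sigma_j\Pr[\{0,j\}\subseteq X].$$
The $\sigma_j$ are independent uniform signs, so the second term is centered and sub-Gaussian with variance proxy $1/m$. Its expected maximum over a menu of size $N$, including the empty entry, is at most $\sqrt{2\ln(N+1)/m}$. By Theorem 2, the menu earns at most
$$\frac52+\sqrt{\frac{\ln(N+1)}{2m}}.$$

Since $0.95\cdot11/4>2.61$, earning 95% of the optimum requires $\ln(N+1)\ge2(0.11)^2m=0.0242\,m$ for large $m$. ∎

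## 8 Conclusion

For additive and unit-demand buyers with independent values, the worst-case fraction of revenue available from $t\le n$ menu entries is $t/n+o(1)$. The growth with $n$ comes entirely from rare, very large values, each of which needs one posted price. The rest of the revenue can be earned by selling constantly many bundles, and the optimal flow for those bundles certifies this.

Two questions remain. The first is the true order of $N(\varepsilon)$, where our tower-type bound is far from the exponential lower bound implied by [BGN17]. The second is where exponential menus become necessary. Additive valuations subject to a matroid constraint contain both of our positive cases, and are a natural class to examine next.
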